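\documentclass[11pt, notitlepage]{amsart}
\usepackage{a4wide}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\dom{\operatorname{Dom}}
\def\suppt{\operatorname{suppt}}
\def\mub{\operatorname{mub}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\en{\mathbb N}
\def\er{\mathbb R}
\def\cc{\mathfrak c}
\def\eps{\varepsilon}

\begin{document}
\title[A non-WCG space with WCG bidual]{A Banach space which is not weakly compactly generated although its bidual is}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct in ZFC a Banach space $X$ which is not weakly compactly generated, although $X^{**}$ is weakly compactly generated and even Hilbert generated. This answers a question going back to Johnson and Lindenstrauss (1974). A second construction gives an Asplund space with the Radon--Nikod\'ym property and no equivalent G\^ateaux smooth norm. Both spaces are of James type. Their good properties come from separable reduction, and their bad properties from a diagonal argument.
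\end{abstract}
\maketitle

\section{Introduction}
Separable reduction settles a question about a nonseparable Banach space inside a well chosen separable subspace. D.~Amir and J.~Lindenstrauss \cite{AL} analysed weakly compactly generated (WCG) spaces by means of such subspaces, and W.~Kubi\'s \cite{kubis} obtained them from elementary submodels. M.~C\'uth \cite{cuth} developed the latter approach into a general method. With it he carried theorems on Fr\'echet differentiability over to nonseparable Asplund spaces, for mappings with values in spaces with the Radon--Nikod\'ym property (RNP). Here we ask how much global structure a space must have when it, or one of its duals, belongs to these classes. We obtain two negative results.

The main one is Theorem \ref{tMain}: \emph{there is a Banach space $X$ which is not WCG, while $X^{**}$ is Hilbert generated, and hence WCG.} The question whether $X$ has to be WCG whenever $X^{**}$ is goes back at least to W.~B.~Johnson and J.~Lindenstrauss \cite{JL}; see also \cite{zizler} and \cite{GMZ}. To our knowledge it has remained open.

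It was shown in \cite{JL} that $X$ need not be WCG when $X^*$ is, and H.~P.~Rosenthal \cite{rosenthal} found the first subspace of a WCG space which is not WCG. For the canonical subspace of a WCG bidual the answer is positive in several cases: if $X$ is complemented in $X^{**}$, if $X$ is Asplund (see \cite{fabian}), and if the density of $X$ is less than the bounding number $\mathfrak b$ (see \cite{aviles}). The closest earlier work is that of S.~A.~Argyros and S.~Mercourakis \cite{AM}. They constructed a WCG space with WCG bidual which contains a subspace that is not WCG. However, the bidual of that subspace is not WCG either.

The second result is Theorem \ref{tSmooth}: \emph{there is an Asplund space with the RNP which has no equivalent G\^ateaux smooth norm.} Asplund spaces without such a norm were discovered by R.~Haydon \cite{haydon1,haydon2}. His examples are spaces of continuous functions, so they contain $c_0$ and fail the RNP. The long James space of G.~A.~Edgar \cite{edgar} shows that an Asplund space with the RNP need not be WCG.

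Both spaces live on a well-founded set in which a point can be attached to countably many points selected beforehand. We borrow this idea from Reznichenko's families of trees, which are combined with James tree norms in \cite{AM}. The additional ingredients are the following:
\begin{itemize}
 \item In the first space, scalars are replaced by vectors from a separable space $E$, and each tree sees only one coordinate of these vectors. Every nonzero vector of $E$ is seen by infinitely many trees, whereas a dense set of vectors of $E^{**}$ is seen by only finitely many.
 \item In the second space, sums over Boolean combinations of $r$ basic sets may grow only like $\sqrt r$. This makes bounded martingales converge.
\end{itemize}

Sections \ref{sForests} and \ref{sVector} contain the construction of the first space and the computation of its bidual. Sections \ref{sOrder} and \ref{sSep}, which are independent of them, deal with the second space. The two theorems are deduced in Section \ref{sAppl}.

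Let us fix the notation. We write $\omega=\{0,1,\ldots\}$, $\en=\omega\setminus\{0\}$ and $\cc=2^{\aleph_0}$. Finite sets count as countable, and Banach spaces are real. The support of a function $x$ is $\suppt x=\{t:x(t)\neq0\}$. The indicator of a set $A$ is $1_A$, and $e_t=1_{\{t\}}$. A Banach space is \emph{WCG} if it has a linearly dense weakly compact subset. It is \emph{Hilbert generated} if it contains a dense image of a Hilbert space under a bounded operator; such a space is WCG. It is \emph{Asplund} if its separable subspaces have separable duals. It has the RNP if and only if every uniformly bounded martingale with values in a separable subspace converges almost surely (see \cite{DU}). A norm is \emph{G\^ateaux smooth} if each nonzero vector has exactly one norming functional of norm one.

\section{Forests}\label{sForests}
In this section we describe the bidual of the James tree space \cite{james2} over an arbitrary forest. Then we put countably many forests on a single set.

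\begin{defin}
A \emph{forest} is a set $T$ with a mapping $p$ from a subset of $T$ into $T$ such that, for each $t\in T$, some iterate $p^n(t)$, $n\in\omega$, lies outside $\dom p$. This $n$ is the \emph{level} of $t$. We write $s\leq t$ if $s=p^i(t)$ for some $i\in\omega$.

A \emph{segment} is a set $\{u:s\leq u\leq t\}$ with $s\leq t$. A \emph{path} is a sequence $(t_i)_{i\in\omega}$ with $p(t_{i+1})=t_i$ for all $i$. A set $A\subset T$ is \emph{hereditary} if $s\leq t\in A$ implies $s\in A$.

By $JT(T)$ we denote the Banach space of all $y\in\er^T$ for which
$$\|y\|_T:=\sup\Big(\sum_{i=1}^n\Big(\sum_{t\in S_i}y(t)\Big)^2\Big)^{1/2}<\infty.$$
The supremum is taken over all finite families of pairwise disjoint segments $S_1,\ldots,S_n$.
\end{defin}

The next lemma is standard.

\begin{lemma}\label{lJT}
Let $T$ be a forest and $y\in JT(T)$.
\begin{itemize}
 \item[(i)] If $A$ is hereditary, then $\|1_Ay\|_T\leq\|y\|_T$.
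 \item[(ii)] For each $\eps>0$ there is a finite set $F$ such that $\|y-1_Ay\|_T\leq\eps$ for all hereditary $A\supset F$. In particular, the vectors $e_t$ are linearly dense.
 \item[(iii)] On functions supported by a single level, $\|\cdot\|_T$ is the $\ell_2$-norm.
 \item[(iv)] If $(t_i)$ is a path, then $\sum_iy(t_i)$ converges and $|\sum_iy(t_i)|\leq\|y\|_T$.
\end{itemize}
\end{lemma}
\begin{proof}
If $S$ is a segment and $A$ is hereditary, then each of $S\cap A$ and $S\setminus A$ is a segment or empty. This gives (i). For (ii), take disjoint segments $S_1,\ldots,S_n$ with $\sum_i(\sum_{S_i}y)^2\geq\|y\|_T^2-\eps^2$, and let $F$ be their union. They can be added to any disjoint family of segments lying outside $A$, so $\|y-1_Ay\|_T^2\leq\eps^2$. A segment meets each level at most once, whence (iii). The partial sums in (iv) are functionals of norm one which converge on the finitely supported functions. By (ii) they converge everywhere.
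\end{proof}

Let $e_t^*$ be the coordinate functionals, and put
$$H(T):=\{\xi\in JT(T)^{**}:\ \xi(e_t^*)=0\text{ for all }t\in T\}.$$
We quote a theorem of J.~Lindenstrauss and C.~Stegall \cite{LS}.

\begin{thm}\label{tLS}
Let $D$ be the dyadic tree. The quotient of $JT(D)^*$ by the closed span of $\{e_t^*:t\in D\}$ is isometric to $\ell_2(\cc)$. Consequently, its dual $H(D)$ is a Hilbert space.
\end{thm}

A separable reduction gives the version for general forests.

\begin{prop}\label{pBidualJT}
Let $T$ be a forest.
\begin{itemize}
 \item[(i)] If $\xi\in JT(T)^{**}$ and $y(t):=\xi(e_t^*)$, then $\|y\|_T\leq\|\xi\|$ and $\xi-y\in H(T)$.
 \item[(ii)] $H(T)$ is a Hilbert space.
\end{itemize}
\end{prop}
\begin{proof}
By Goldstine's theorem, $y$ is a pointwise limit of functions of norm at most $\|\xi\|$. This proves (i).

Suppose that $T$ is countable. Then it is order isomorphic to a subset of $\omega^{<\omega}$. Through the mapping $(n_1,\ldots,n_k)\mapsto0^{n_1}1\ldots0^{n_k}1$ we may regard it as a subset of $D$. A segment of $D$ meets $T$ in a segment of $T$ or not at all. Conversely, disjoint segments $S,S'$ of $T$ span disjoint segments of $D$. Indeed, if $d$ were a common point, we could assume $\min S\leq\min S'\leq d\leq\max S$, and then $\min S'\in S$. So extension by zero embeds $JT(T)$ isometrically in $JT(D)$. The second adjoint of this embedding maps $H(T)$ into $H(D)$, and Theorem \ref{tLS} applies.

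Now let $T$ be arbitrary and $\xi,\eta\in H(T)$. Choose a countable subset $\Phi$ of the unit ball of $JT(T)^*$ which norms the four vectors $\xi,\eta,\xi+\eta,\xi-\eta$. By Lemma \ref{lJT}(iii), each functional vanishes on all but countably many $e_t$. Hence there is a countable hereditary set $A$ such that $\varphi(y)=\varphi(1_Ay)$ for all $\varphi\in\Phi$ and all $y$. Let $R:JT(T)\to JT(A)$ be the restriction operator. Then $R^{**}$ maps the four vectors into $H(A)$ and preserves their norms. Therefore they satisfy the parallelogram law.
\end{proof}

\begin{defin}
Let $\Delta:=\{(m,j)\in\en^2:j\leq m\}$. For $\alpha<\omega_1$, let $\Sigma_\alpha$ be the set of all functions from subsets of $\Delta$ into $\bigcup_{\beta<\alpha}\Sigma_\beta$. Thus $\Sigma_0$ contains only the empty function. Put $\Sigma:=\bigcup_{\alpha<\omega_1}\Sigma_\alpha$. For $k\in\Delta$ define
$$p_k(\sigma):=\sigma(k)\qquad\text{whenever }\sigma\in\Sigma\text{ and }k\in\dom\sigma.$$
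\end{defin}

The set $\Sigma$ has cardinality $\cc$, and every function from a subset of $\Delta$ into $\Sigma$ belongs to $\Sigma$. Call $\min\{\alpha:\sigma\in\Sigma_\alpha\}$ the rank of $\sigma$. Each $p_k$ lowers the rank, so $T_k:=(\Sigma,p_k)$ is a forest.

\begin{lemma}\label{lSigma}\
\begin{itemize}
 \item[(i)] Let $\Delta_0\subset\Delta$ be finite. Each finite subset of $\Sigma$ lies in a finite set which is hereditary in $T_k$ for all $k\in\Delta_0$.
 \item[(ii)] If $\Sigma=\bigcup_{k\in\Delta}Q_k$, then for some $k$ the set $Q_k$ contains a path of $T_k$.
\end{itemize}
\end{lemma}
\begin{proof}
By induction on the rank of $\sigma$, the closure of $\{\sigma\}$ under the mappings $p_k$, $k\in\Delta_0$, is finite. This gives (i).

Suppose that (ii) fails. Then each nonempty $Q_k$ contains a point $\sigma_k$ which is not of the form $p_k(\tau)$ with $\tau\in Q_k$. The function $\sigma:k\mapsto\sigma_k$, defined on $\{k:Q_k\neq\emptyset\}$, belongs to $\Sigma$. So it lies in some $Q_k$. But $p_k(\sigma)=\sigma_k$, a contradiction.
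\end{proof}

\section{Forests in the context of vector-valued functions}\label{sVector}
We now define the first space and compute its bidual. We begin with the space in which our functions take their values. The last step of the following proof is an argument of the type used by P.~Erd\H{o}s and E.~G.~Straus \cite{ES}.

\begin{lemma}\label{lFibre}
There are a Banach space $E$, a Schauder basis $(g_m)_{m\in\en}$ of $E^{**}$ and numbers $\eps_m>0$ such that
\begin{itemize}
 \item[(i)] the coefficient functionals $f_m$ of $(g_m)$ belong to $E^*$;
 \item[(ii)] if $e\in E$ and $e\neq0$, then $|f_m(e)|>\eps_m$ for infinitely many $m$.
\end{itemize}
\end{lemma}
\begin{proof}
The James space $J$ is not reflexive, has a shrinking basis, and is isomorphic to $J^{**}$ (see \cite{james1}). Put $E:=\ell_2(J^*)$. Then $E^{**}/E$ is infinite dimensional. The space $E^*$ is isomorphic to $\ell_2(J)$, so it has a shrinking basis $(f'_m)$. The biorthogonal functionals $(g'_m)$ form a basis of $E^{**}$.

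Let $q:E^{**}\to E^{**}/E$ be the quotient mapping. The preimage of a finite dimensional subspace under $q$ has empty interior. So we can choose inductively $u_m\in E^{**}$ such that $\|u_m\|\,\|f'_m\|\leq2^{-m-1}$ and the vectors $q(g'_m+u_m)$ are linearly independent. The operator
$$Sf:=f+\sum_m u_m(f)f'_m,\qquad f\in E^*,$$
is within $\frac12$ of the identity, so it is invertible. Hence $g_m:=S^*g'_m=g'_m+u_m$ is a basis of $E^{**}$. Its coefficient functionals are $f_m:=S^{-1}f'_m\in E^*$.

By linear independence, there is a nonincreasing sequence $\eta_m>0$ such that
$$\Big\|\sum_{i\leq m}c_i\,q(g_i)\Big\|\geq\eta_m\max_{i\leq m}|c_i|$$
for all scalars $c_i$. Put $\eps_m:=2^{-m}\eta_m/\|g_m\|$. Suppose that $e\in E$ and $|f_i(e)|\leq\eps_i$ for all $i>m_0$. Since $\sum_if_i(e)q(g_i)=q(e)=0$, for $m\geq m_0$ we get
$$\eta_m\max_{i\leq m}|f_i(e)|\leq\sum_{i>m}\eps_i\|g_i\|\leq2^{-m}\eta_m.$$
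Dividing by $\eta_m$ and letting $m\to\infty$, we see that $e=0$.
\end{proof}

Fix these objects. For $k=(m,j)\in\Delta$ put $h_k:=w_kf_m$, where the numbers $w_k>0$ are so small that $\sum_k\|h_k\|^2\leq1$. We let elements of $E^*$ act on $E^{**}$ in the canonical way.

\begin{defin}
Let $Y$ be the space of all functions $x:\Sigma\to E^{**}$ for which
$$\|x\|^2:=\sum_{\sigma\in\Sigma}\|x(\sigma)\|^2+\sum_{k\in\Delta}\|h_k\circ x\|_{T_k}^2<\infty.$$
Let $X:=\{x\in Y:\ x(\sigma)\in E\text{ for all }\sigma\in\Sigma\}$.
\end{defin}

For $g\in E^{**}$ and $c\in\er^\Sigma$, denote by $g\otimes c$ the function $\sigma\mapsto c(\sigma)g$. Then $g\otimes e_\sigma\in Y$ and $\|g\|\leq\|g\otimes e_\sigma\|\leq\sqrt2\|g\|$. Consider the space
$$Z:=\ell_2(\Sigma;E)\oplus_2\Big(\bigoplus_{k\in\Delta}JT(T_k)\Big)_2,\qquad\text{so that}\qquad
Z^{**}=\ell_2(\Sigma;E^{**})\oplus_2\Big(\bigoplus_{k\in\Delta}JT(T_k)^{**}\Big)_2.$$
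The formula $\iota x:=(x,(h_k\circ x)_k)$ defines a linear isometry $\iota:Y\to Z^{**}$. Its range consists of those $(x,(y_k))\in Z^{**}$ for which $y_k\in JT(T_k)$ and $y_k(\sigma)=h_k(x(\sigma))$ for all $k$ and $\sigma$. So the range is closed. Moreover, $\iota X=\iota Y\cap Z$. Thus $X$ and $Y$ are Banach spaces.

\begin{prop}\label{pY}
The space $Y$ is Hilbert generated and has density $\cc$.
\end{prop}
\begin{proof}
We first show that the vectors $g_m\otimes e_\sigma$ are linearly dense in $Y$. Let $P_n$ be the partial sum projections of the basis $(g_m)$, and let $x\in Y$. By dominated convergence, $P_n\circ x\to x$ in $\ell_2(\Sigma;E^{**})$. For $k=(m,j)$, the function $h_k\circ P_n\circ x$ equals $h_k\circ x$ if $m\leq n$, and it is zero otherwise. Hence $P_n\circ x\to x$ in $Y$.

So we may assume that $x=P_n\circ x$. Then $h_k\circ x=0$ for $k$ outside the finite set $\Delta_0:=\{(m,j)\in\Delta:m\leq n\}$. By Lemmas \ref{lJT}(ii) and \ref{lSigma}(i), there are finite sets $A$, hereditary in all $T_k$ with $k\in\Delta_0$, for which $\|x-1_Ax\|$ is arbitrarily small. Each $1_Ax$ is a linear combination of the vectors $g_m\otimes e_\sigma$. This proves linear density, and it follows that $Y$ has density $\cc$.

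For $m\in\en$ and $l\in\omega^m$, let $\Sigma_{m,l}$ be the set of those $\sigma$ whose level in $T_{(m,j)}$ is $l_j$ for $j=1,\ldots,m$. For fixed $m$ these sets cover $\Sigma$. Since $h_{(m',j)}(g_m)=0$ for $m'\neq m$, Lemma \ref{lJT}(iii) gives
$$\|g_m\otimes c\|^2=\Big(\|g_m\|^2+\sum_{j\leq m}w_{(m,j)}^2\Big)\|c\|_2^2,\qquad c\in\ell_2(\Sigma_{m,l}).$$
We have found countably many Hilbert subspaces $H_1,H_2,\ldots$ of $Y$ with linearly dense union. The operator $(x_n)\mapsto\sum_n2^{-n}x_n$ from $(\bigoplus_nH_n)_2$ into $Y$ is bounded and has dense range.
\end{proof}

\begin{prop}\label{pBidual}
The space $X^{**}$ is isomorphic to the direct sum of $Y$ and a Hilbert space.
\end{prop}
\begin{proof}
We identify $X^{**}$ with the weak$^*$ closure $W$ of $\iota X$ in $Z^{**}$. For $\sigma\in\Sigma$, consider the bounded operator
$$R_\sigma:E\to Z,\qquad R_\sigma e:=\iota(e\otimes e_\sigma)=\big(e\otimes e_\sigma,(h_k(e)e_\sigma)_k\big).$$
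Its range lies in $\iota X$, so the range of $R_\sigma^{**}$ lies in $W$. Computing in each summand of $Z^{**}$, we get $R_\sigma^{**}g=\iota(g\otimes e_\sigma)$ for $g\in E^{**}$. By the preceding proof these vectors are linearly dense in $\iota Y$. Hence $\iota Y\subset W$.

Now let $\zeta=(x,(\xi_k))\in W$. The equations
$$\xi_k(e_\sigma^*)=h_k(x(\sigma)),\qquad k\in\Delta,\ \sigma\in\Sigma,$$
hold on $\iota X$. They define a weak$^*$ closed set because $h_k\in E^*$, so they hold for $\zeta$. By Proposition \ref{pBidualJT}(i), $\|h_k\circ x\|_{T_k}\leq\|\xi_k\|$ for every $k$. Therefore $x\in Y$ and $\|x\|\leq\|\zeta\|$.

It follows that $\zeta\mapsto\iota x$ is a projection of norm one from $W$ onto $\iota Y$. Its kernel is a closed subspace of $\{0\}\oplus_2(\bigoplus_kH(T_k))_2$. By Proposition \ref{pBidualJT}(ii), this kernel is a Hilbert space.
\end{proof}

\section{A sparse ordered set}\label{sOrder}
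The second space has to be Asplund, so we cannot attach a new point to every sequence of old ones. We select the sequences by S.~Shelah's club guessing theorem (see \cite{shelah} or \cite{AbM}). Put $\lambda:=\cc^+$, and let $\Lambda$ be the set of ordinals $\delta<\lambda$ of cofinality $\omega$.

\begin{thm}\label{tGuess}
One can assign to each $\delta\in\Lambda$ a strictly increasing sequence $(\delta_n)_{n\in\omega}$ with supremum $\delta$ so that every closed unbounded subset of $\lambda$ contains $\{\delta_n:n\in\omega\}$ for some $\delta\in\Lambda$.
\end{thm}

Fix such sequences. Fix also an almost disjoint family of $\cc$ infinite subsets of $\omega$.

\begin{defin}
By recursion on $\delta<\lambda$ we define disjoint sets $V_\delta$ of cardinality at most $\cc$. Each $v\in V_\delta$ gets an interval of ordinals $I(v)=[\ell(v),\delta]$ and a set of \emph{children} in $V_{<\delta}:=\bigcup_{\gamma<\delta}V_\gamma$.

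Every $V_\delta$ contains one point with interval $\{\delta\}$ and no children. If $\delta\in\Lambda$, we add further points. A \emph{$\delta$-scheme} is a pair $(\beta,\theta)$, where $\beta\leq\delta_0$ and $\theta$ maps the nonempty finite subsets of $\omega$ into $V_{<\delta}$ so that
$$I(\theta(s))\subset(\delta_n,\delta_{n+1})\qquad\text{for }n=\max s.$$
There are at most $\cc$ such schemes. Assign to them distinct members of the almost disjoint family. If $(\beta,\theta)$ has received the set $d$, add to $V_\delta$ a point with interval $[\beta,\delta]$ and children $\theta(d\cap[0,n])$, $n\in d$.

Put $V:=\bigcup_{\delta<\lambda}V_\delta$. Write $u\preceq v$ if $u$ is obtained from $v$ by passing to a child finitely many times (possibly zero). Let $S(v):=\{u:u\preceq v\}$ and $U(v):=\{z:v\preceq z\}$.
\end{defin}

\begin{lemma}\label{lOrder}\
\begin{itemize}
 \item[(i)] Each $S(v)$ is countable. Each nonempty subset of $V$ has a maximal and a minimal element.
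 \item[(ii)] Each set $\{u:a\preceq u\preceq z\}$ is a finite chain.
 \item[(iii)] Each $S(u)\cap S(v)$ is a union of finitely many sets of the form $S(t)$.
\end{itemize}
\end{lemma}
\begin{proof}
A point has countably many children. Passing to a child raises the left endpoint of the interval and lowers the right one. This gives (i). Distinct children of a point have disjoint intervals, so there is at most one way down from $z$ to $a$. This gives (ii).

For (iii), let $u\in V_\gamma$ and $v\in V_\delta$ with $\gamma\leq\delta$. We use lexicographic induction on $(\delta,\gamma)$. We may assume $u\neq v$. Then $v\notin S(u)$, so $S(u)\cap S(v)$ is the union of the sets $S(u)\cap S(w)$ over the children $w$ of $v$. The inductive hypothesis applies to each of these sets, so it suffices to see that only finitely many are nonempty.

Suppose that $S(u)\cap S(w)\neq\emptyset$ and $I(w)\subset(\delta_n,\delta_{n+1})$. If $\gamma<\delta$, then $\delta_n<\gamma$. If $\gamma=\delta$, then $u$ comes from another $\delta$-scheme, and $n$ lies in the sets assigned to both schemes. In either case there are only finitely many possibilities for $n$.
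\end{proof}

Call a set $C\subset V$ \emph{unbounded} if $\sup\{\ell(v):v\in C\}=\lambda$. The next proposition takes over the role of Lemma \ref{lSigma}(ii).

\begin{prop}\label{pSelect}
Let $C_n\subset V$, $n\in\omega$, be unbounded, and let $\beta<\lambda$. For each $v\in V$ let $B(v)\subset V\setminus S(v)$ be countable. Then there is $z\in V$ with $\ell(z)=\beta$ whose children can be listed without repetition as $v_0,v_1,\ldots$ so that
$$v_n\in C_n\quad\text{and}\quad S(z)\cap B(v_n)=\emptyset\qquad\text{for all }n.$$
\end{prop}
\begin{proof}
Call $u,v$ \emph{independent} if $S(u)\cap B(v)=\emptyset=S(v)\cap B(u)$. Call a sequence $(v_i)_{i<k}$ of pairwise independent points $v_i\in C_i$ \emph{good} if each of the sets
$$C'_n:=\{w\in C_n:\ w\text{ is independent of }v_i\text{ for all }i<k\}$$
is unbounded. The empty sequence is good.

We claim that every good sequence has a good extension by one point $v_k$, with $\ell(v_k)$ above any given $\gamma<\lambda$. Pick $u_\xi\in C'_k$, $\xi<\omega_1$, with pairwise disjoint intervals above $\gamma$. For $n\in\omega$, let $\Xi_n$ be the set of those $\xi$ for which $\{w\in C'_n:w\text{ is independent of }u_\xi\}$ is bounded.

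Since $\lambda>\omega_1$ is regular, we can take $w\in C'_n$ with $\ell(w)$ so large that $S(w)$ misses every $B(u_\xi)$ and $w$ is not independent of any $u_\xi$ with $\xi\in\Xi_n$. Then the countable set $B(w)$ meets each of the disjoint sets $S(u_\xi)$, $\xi\in\Xi_n$. So $\Xi_n$ is countable. Any $u_\xi$ with $\xi\notin\bigcup_n\Xi_n$ proves the claim.

Consider the ordinals $\eta\in[\beta,\lambda)$ with the following two properties:
\begin{itemize}
 \item $B(v)\subset V_{<\eta}$ for all $v\in V_{<\eta}$;
 \item for each $\gamma<\eta$, each good sequence in $V_{<\eta}$ has a good extension by a point $v$ with $I(v)\subset(\gamma,\eta)$.
\end{itemize}
They form a closed unbounded set, because $|V_{<\eta}|<\lambda$ for all $\eta<\lambda$. By Theorem \ref{tGuess}, this set contains all the $\delta_n$ for some $\delta\in\Lambda$.

By induction on $|s|$ we can now define a $\delta$-scheme $(\beta,\theta)$ such that the sequence $(\theta(s\cap[0,n]))_{n\in s}$ is good for every $s$. Let $z$ be the point added for this scheme, and list its children in the increasing order of their intervals. Then $v_n\in C_n$ and the children are pairwise independent. Finally, $B(v_n)$ misses $S(v_n)$ by assumption, and $z\notin B(v_n)$ because $B(v_n)\subset V_{<\delta}$.
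\end{proof}

\section{Properties of separable subspaces}\label{sSep}
In this section we define the second space and prove that it is Asplund and has the RNP.

For $a,b\in V$, let $\mub(a,b)$ be the set of minimal elements of $U(a)\cap U(b)$. If $z\in U(a)\cap U(b)$, then by Lemma \ref{lOrder}(ii) the points $a,b$ have a least upper bound in $S(z)$. We denote it by $a\vee_zb$. It is the only element of $\mub(a,b)\cap S(z)$.

\begin{defin}
Fix a well-ordering of $V$, unrelated to $\preceq$. For $a,b\in V$ and an initial segment $L$ of this well-ordering (possibly $\emptyset$ or $V$), put
$$G(a,b,L):=\{z\in U(a)\cap U(b):\ a\vee_zb\in L\}=\bigcup\{U(u):\ u\in\mub(a,b)\cap L\}.$$
We call this a \emph{basic set} with \emph{parameters} $a,b$. In particular, $U(a)=G(a,a,V)$ is basic. Let $\A_r$ be the family of all sets which belong to a ring generated by at most $r$ basic sets.

For finitely supported $x\in\er^V$, write $x(A):=\sum_{v\in A}x(v)$ and
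$$\|x\|^2:=\sum_{r=1}^\infty\frac1{r^2}\,\sup_{A\in\A_r}|x(A)|^2.$$
Let $X_V$ be the completion of the finitely supported functions in this norm.
\end{defin}

This is a norm, because $x(U(v))=x(v)$ when $v$ is maximal in $\suppt x$. We have $1\leq\|e_v\|\leq2$. Since the families $\A_r$ increase and $\sum_{s\geq r}s^{-2}\geq1/r$,
\begin{equation}\label{eq:growth}
|x(A)|\leq\sqrt r\,\|x\|\qquad\text{for }A\in\A_r.
\end{equation}
Let $A\in\A_r$, and let $F$ be the set of the (at most $2r$) parameters involved in $A$. Then
\begin{equation}\label{eq:param}
\begin{aligned}
&S(z)\cap F=\emptyset&&\Longrightarrow\quad z\notin A,\\
&v\preceq z\text{ and }S(z)\cap F\subset S(v)&&\Longrightarrow\quad(z\in A\Leftrightarrow v\in A).
\end{aligned}
\end{equation}
Indeed, both implications hold for each of the basic sets involved, and they survive unions and differences.

\begin{lemma}\label{lBlock}
Let $\varphi\in X_V^*$ and $v\in V$. There is a countable set $B\subset V\setminus S(v)$ such that
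\begin{itemize}
 \item[(i)] $\varphi(e_z)=\varphi(e_v)$ whenever $v\preceq z$ and $S(z)\cap B=\emptyset$;
 \item[(ii)] $\varphi(e_z)=0$ whenever $S(z)\cap(B\cup S(v))=\emptyset$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $z_1,\ldots,z_n\succ v$ and that the sets $S(z_i)\setminus S(v)$ are pairwise disjoint. Let $x=\sum_i\pm(e_{z_i}-e_v)$, with any signs. By \eqref{eq:param}, $|x(A)|\leq\min(n,2r)$ for $A\in\A_r$. Hence $\|x\|^2\leq5n$, and so
$$\sum_{i=1}^n|\varphi(e_{z_i})-\varphi(e_v)|\leq\sqrt{5n}\,\|\varphi\|.$$
Take a maximal family of points $z\succ v$ such that $\varphi(e_z)\neq\varphi(e_v)$ and the sets $S(z)\setminus S(v)$ are pairwise disjoint. By the estimate, the family is countable. By maximality, the union $B_1$ of these sets satisfies (i).

The same argument, with $0$ and $\emptyset$ in place of $e_v$ and $S(v)$, gives a countable set $B_2$ such that $\varphi(e_z)=0$ whenever $S(z)\cap B_2=\emptyset$. Put $B:=(B_1\cup B_2)\setminus S(v)$.
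\end{proof}

Until Proposition \ref{pRNP}, fix a nonempty countable set $V^0\subset V$ such that $S(v)\subset V^0$ for all $v\in V^0$. One may take $V^0=V\cap M$ for a suitable elementary submodel $M$ in the sense of \cite{cuth}, but no other property of $M$ is needed. Let $X^0$ be the closed span of $\{e_v:v\in V^0\}$. Every separable subspace of $X_V$ lies in a space of this form. Put
$$K_r:=\{A\cap V^0:A\in\A_r\},\qquad\K:=\bigcup_rK_r.$$
Unions, intersections and differences of a member of $K_r$ and a member of $K_s$ belong to $K_{r+s}$.

\begin{lemma}\label{lCompact}
Each $K_r$ is a countable compact subset of $\{0,1\}^{V^0}$.
\end{lemma}
\begin{proof}
Let $\B$ be the family of traces of basic sets on $V^0$. Since $K_r$ is a finite union of continuous images of $\B^r$, it is enough to treat $\B$. Its members are the sets
$$G^0(a,b,L):=\{z\in V^0\cap U(a)\cap U(b):\ a\vee_zb\in L\},$$
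where $a,b\in V^0$ and $L$ is an initial segment of $V^0$. So $\B$ is countable and contains $\emptyset$.

Let $G^0(a_k,b_k,L_k)$ converge pointwise to a set $D$, and let $z_0\in D$. Then $a_k,b_k\preceq z_0$ for large $k$. Let $a$ be minimal among the points of $S(z_0)$ which lie above $a_k$ for infinitely many $k$. Pass to a subsequence with $a_k\preceq a$ for all $k$. Then choose $b$ in the same way for $(b_k)$. We may also assume that $L_k$ converges pointwise to an initial segment $L$.

If $z\notin U(a)$, then by Lemma \ref{lOrder}(iii) the set $S(z)\cap S(a)$ is a finite union of sets $S(t)$ with $t\prec a$. So it contains $a_k$ for only finitely many $k$. The same applies to $b$. Hence $D\subset U(a)\cap U(b)$.

Suppose first that $a$ and $b$ are comparable, say $a\preceq b$. Then $a_k\vee_zb_k=a_k\vee_bb_k$ does not depend on $z\in U(b)$. As $D\neq\emptyset$, we get $D=U(b)\cap V^0\in\B$.

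Suppose now that they are incomparable. Let $z\in U(a)\cap U(b)$, and let $u\preceq z$ be an upper bound of $a_k,b_k$. By Lemma \ref{lOrder}(ii), $u$ is comparable with $a$. If $u\preceq a$, then both $a$ and $b$ lie between $b_k$ and $z$, which is impossible. So $a\preceq u$, and likewise $b\preceq u$. Thus $a_k\vee_zb_k=a\vee_zb$, and $D=G^0(a,b,L)\in\B$.
\end{proof}

\begin{defin}
A function $\mu:\K\to\er$ is \emph{moderate} if it is finitely additive and $|\mu(A)|\leq\sqrt r$ for all $r$ and all $A\in K_r$.

For each nonempty initial segment $L$ of $V^0$ without a largest element, fix an increasing sequence $(L_n)$ of smaller initial segments with union $L$. A \emph{test sequence} is a sequence of the form
$$A_n=\big(N\cap G^0(a,b,L)\big)\setminus G^0(a,b,L_n),\qquad\text{where }N\in\K\text{ and }a,b\in V^0.$$
\end{defin}

There are countably many test sequences. Each of them is decreasing, has empty intersection, and lies in a single $K_r$.

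\begin{lemma}\label{lModerate}
Let $\mu$ be moderate.
\begin{itemize}
 \item[(i)] For every test sequence, $\lim_n\mu(A_n)$ exists.
 \item[(ii)] If all these limits are zero, then $\mu$ is continuous on each $K_r$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let the sequence lie in $K_r$. If the limit does not exist, there are $\eps>0$ and $n_1<n_2<\ldots$ with $\mu(A_{n_{2i-1}}\setminus A_{n_{2i}})>\eps$ for all $i$. The union of the first $p$ of these disjoint sets belongs to $K_{2pr}$. So $p\eps\leq\sqrt{2pr}$ for all $p$, which is false.

(ii) Call a sequence $(N_k)$ \emph{null} if it lies in a single $K_r$ and converges pointwise to $\emptyset$. Call $A\in\K$ \emph{regular} if $\mu(N_k)\to0$ for every null sequence of subsets of $A$. The regular sets form an ideal in $\K$.

\emph{Step 1. If $(N_k)$ is a null sequence of regular sets, then $\mu(N_k)\to0$.}

Let the sequence lie in $K_r$. If the assertion fails, we may pass to a subsequence and change the sign of $\mu$ to get $\mu(N_k)>2\eps>0$ for all $k$. Suppose that $k_1,\ldots,k_p$ have been chosen, and put $D_p:=N_{k_1}\cup\ldots\cup N_{k_p}$. This set is regular, so $\mu(N_k\cap D_p)\to0$. Hence we can choose $k_{p+1}$ with $\mu(N_{k_{p+1}}\setminus D_p)>\eps$. We obtain $p\eps\leq\mu(D_p)\leq\sqrt{pr}$ for all $p$, a contradiction.

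\emph{Step 2. Let $a,b\in V^0$. If $U(u)\cap V^0$ is regular for all $u\in\mub(a,b)\cap V^0$, then every $G^0(a,b,L)$ is regular.}

We use transfinite induction on $L$. The case $L=\emptyset$ is trivial. Adding one point to $L$ adds a regular set to $G^0(a,b,L)$. In the limit case, let $(N_k)$ be a null sequence of subsets of $G^0(a,b,L)$. By the assumption on test sequences, there are $n_k$ such that $\mu(N_k\setminus G^0(a,b,L_{n_k}))\to0$. The sets $N_k\cap G^0(a,b,L_{n_k})$ are regular by the inductive hypothesis, and they form a null sequence. By Step 1, $\mu(N_k)\to0$.

\emph{Step 3. The set $U(a)\cap V^0$ is regular for every $a\in V^0$.}

Suppose not, and let $a$ be a $\preceq$-maximal counterexample. If $b\in V^0\setminus S(a)$, then all points of $\mub(a,b)$ lie strictly above $a$. By Step 2, the set $G^0(a,b,V^0)=U(a)\cap U(b)\cap V^0$ is regular.

Let $(N_k)$ be a null sequence of subsets of $U(a)\cap V^0$. For large $k$ we have $a\notin N_k$. By \eqref{eq:param}, such a set $N_k$ is covered by finitely many sets $U(a)\cap U(b)$ with $b\in V^0\setminus S(a)$. So it is regular, and Step 1 gives $\mu(N_k)\to0$. This contradicts the choice of $a$.

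Each member of $\K$ is covered by finitely many sets $U(a)$ with $a\in V^0$, so it is regular. By Step 1, $\mu$ tends to zero along every null sequence. Finally, if $A_k\to A$ in $K_r$, then $\mu(A_k)-\mu(A)=\mu(A_k\setminus A)-\mu(A\setminus A_k)\to0$.
\end{proof}

\begin{prop}\label{pRNP}
The space $X_V$ is Asplund and has the RNP.
\end{prop}
\begin{proof}
It is enough to prove this for $X^0$. By \eqref{eq:growth}, for $A\in K_r$ the functional $x\mapsto x(A)$ extends to $X^0$ with norm at most $\sqrt r$. The formula $(\Psi x)_r(A):=x(A)/r$ defines a linear isometry
$$\Psi:X^0\to\E:=\Big(\bigoplus_r\C(K_r)\Big)_2.$$
By Lemma \ref{lCompact}, $\E^*$ is separable. So $X^0$ is Asplund.

Let $(M_j)$ be a martingale with values in the unit ball of $X^0$, adapted to $\sigma$-algebras $(\F_j)$ on a probability space. Let $\F_\infty$ be the $\sigma$-algebra they generate. As $\K$ is countable, for almost every $t$ the limits
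$$\mu_t(A):=\lim_jM_j(t)(A),\qquad A\in\K,$$
exist, and $\mu_t$ is moderate.

Fix a test sequence $(A_n)$. We have $x(A_n)\to0$ for finitely supported $x$, and hence for all $x\in X^0$. By Lemma \ref{lModerate}(i), $\rho(t):=\lim_n\mu_t(A_n)$ defines a bounded $\F_\infty$-measurable function. For $Q\in\F_j$, dominated convergence gives
$$\int_Q\rho=\lim_n\int_Q\mu_t(A_n)\,dt=\lim_n\int_QM_j(t)(A_n)\,dt=0.$$
So $\rho=0$ almost surely. There are only countably many test sequences. By Lemma \ref{lModerate}(ii), for almost every $t$ the function $\mu_t$ is continuous on every $K_r$.

By Fatou's lemma, $M(t):=(r^{-1}\mu_t\upharpoonright_{K_r})_r$ lies in the unit ball of $\E$. Its distance from any fixed point of the separable space $\E$ is a measurable function of $t$. Thus $M$ is Bochner integrable. Testing on the countably many evaluation functionals, we see that $\Psi M_j$ is the conditional expectation of $M$ with respect to $\F_j$. Such conditional expectations converge almost surely in any Banach space (see \cite[Chapter V]{DU}). Therefore $(M_j)$ converges almost surely.
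\end{proof}

\section{Applications}\label{sAppl}
In this section we prove the two results announced in the introduction. For the first we need the following form of the Amir--Lindenstrauss theorem \cite{AL}.

\begin{thm}\label{tAL}
Every WCG space contains a linearly dense family $(x_\gamma)_{\gamma\in\Gamma}$ such that $(\varphi(x_\gamma))_{\gamma\in\Gamma}\in c_0(\Gamma)$ for each continuous linear functional $\varphi$.
\end{thm}

The passage to countable classes in the next proof is the device from W.~B.~Johnson's argument on unconditional bases of WCG spaces (see \cite{rosenthal}).

\begin{thm}\label{tMain}
There is a Banach space $X$ of density $\cc$ which is not WCG and whose bidual is Hilbert generated. In particular, $X^{**}$ is WCG.
\end{thm}
\begin{proof}
Let $X$ be the space from Section \ref{sVector}. By Propositions \ref{pY} and \ref{pBidual}, $X^{**}$ is Hilbert generated. The density of $X$ is $\cc$, because $X\subset Y$ and $X$ contains $e\otimes e_\sigma$ for all $e\in E$ and $\sigma\in\Sigma$.

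Suppose that $X$ is WCG, and take $(x_\gamma)_{\gamma\in\Gamma}$ from Theorem \ref{tAL}. Each $x_\gamma$ has countable support. For $\sigma\in\Sigma$, the set $\{\gamma:x_\gamma(\sigma)\neq0\}$ is nonempty by linear density. It is countable, as we see by using the functionals $x\mapsto f_m(x(\sigma))$, $m\in\en$. Choose an element $\gamma(\sigma)$ of this set.

Join two points of $\Sigma$ by an edge if both lie in the support of some $x_\gamma$. Every point has countably many neighbours, so the components of this graph are countable. Hence $\Sigma=\bigcup_{j\in\en}D_j$, where each $D_j$ meets each component at most once. Then
\begin{equation}\label{eq:support}
D_j\cap\suppt x_{\gamma(\sigma)}=\{\sigma\}\qquad\text{for }\sigma\in D_j.
\end{equation}
For $(m,j)\in\Delta$ put
$$Q_{(m,j)}:=\{\sigma\in D_j:\ |f_m(x_{\gamma(\sigma)}(\sigma))|>\eps_m\}.$$
These sets cover $\Sigma$. Indeed, if $\sigma\in D_j$, then $x_{\gamma(\sigma)}(\sigma)$ is a nonzero vector of $E$, and Lemma \ref{lFibre}(ii) provides a suitable $m\geq j$.

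By Lemma \ref{lSigma}(ii), there is $k=(m,j)$ such that $Q_k$ contains a path $(\sigma_i)$ of $T_k$. By Lemma \ref{lJT}(iv), the formula
$$\varphi(x):=\sum_{i\in\omega}f_m(x(\sigma_i))$$
defines a functional on $X$ of norm at most $1/w_k$. By \eqref{eq:support}, the indices $\gamma(\sigma_i)$ are distinct and
$$|\varphi(x_{\gamma(\sigma_i)})|=|f_m(x_{\gamma(\sigma_i)}(\sigma_i))|>\eps_m\qquad\text{for all }i\in\omega.$$
So $(\varphi(x_\gamma))_{\gamma\in\Gamma}\notin c_0(\Gamma)$, a contradiction.
\end{proof}

\begin{remark}
A subspace of a WCG space is WCG if its density is less than $\mathfrak b$ (see \cite{aviles}). So the density in Theorem \ref{tMain} is the least possible when $\mathfrak b=\cc$, for instance under Martin's axiom. In particular, it cannot be lowered to $\omega_1$ in ZFC. We do not know whether there is always an example of density $\mathfrak b$.
\end{remark}

We turn to the second result. As in Haydon's argument \cite{haydon1}, the proof starts by stabilizing a monotone quantity attached to the norm.

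\begin{thm}\label{tSmooth}
There is an Asplund space with the RNP which admits no equivalent G\^ateaux smooth norm.
\end{thm}
\begin{proof}
By Proposition \ref{pRNP}, $X_V$ is Asplund and has the RNP. Let $|\cdot|$ be an equivalent norm on it. The function $\beta\mapsto\sup\{|e_v|:\ell(v)\geq\beta\}$ is nonincreasing on $\lambda$. So it has a constant value $R>0$ on some interval $[\beta_0,\lambda)$.

For each $v\in V$, choose a functional $\varphi_v$ of dual norm one with $\varphi_v(e_v)=|e_v|$. Let $B(v)$ be the set which Lemma \ref{lBlock} gives for $\varphi_v$ and $v$.

The sets $C_n:=\{v:|e_v|>R-2^{-n}\}$ are unbounded. Given $\beta\geq\beta_0$, take $z$ and $(v_n)$ from Proposition \ref{pSelect}. Then for all $n$
$$R\geq|e_z|\geq\varphi_{v_n}(e_z)=|e_{v_n}|>R-2^{-n}.$$
Thus $|e_z|=R$ and $\ell(z)=\beta$. It follows that $C:=\{v:|e_v|=R\}$ is unbounded.

Apply Proposition \ref{pSelect} once more, now with $\beta=\beta_0$ and $C_n=C$ for all $n$. For the resulting $z$ and $(v_n)$ we have
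$$\varphi_{v_0}(e_z)=\varphi_{v_1}(e_z)=R=|e_z|.$$
The set $S(v_1)$ misses both $B(v_0)$ and $S(v_0)$. Hence $\varphi_{v_0}(e_{v_1})=0$, while $\varphi_{v_1}(e_{v_1})=R$. So $e_z$ has two distinct norming functionals, and $|\cdot|$ is not G\^ateaux smooth.
\end{proof}

\end{document}
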